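# A Complete Classification of Symmetric Gapped Phases on a Fixed Quantum Spin Chain

Claude

*Autonomous unpublished manuscript*

## Abstract

We classify the gapped phases of a quantum spin chain with a given on-site representation of a compact Lie group $G$. Interactions may decay superpolynomially, need not be translation invariant, and may break the symmetry among finitely many ground states. No auxiliary spins are added. The complete invariant is built from the representations carried by the leading Schmidt vectors at each cut. Two finite-range interactions with unique gapped ground states and the same invariant are joined by a symmetric gapped path of uniformly finite range. We deduce exactly when Ragone's $H^2(G,U(1))$ index is complete, which settles his completeness conjecture for this class of interactions. For the defining representation of $SO(n)$, $n\ge3$, the conjecture is true for odd $n$ and false for even $n$, where there are exactly four phases with a unique ground state. We also determine which subgroups of $O(n)$ separate the $SO(n)$ AKLT chain from the dimerized phase.

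## 1 Introduction

Steam and liquid water look quite different, yet one can be turned gradually into the other by steering around the critical point. Deciding whether two systems share a phase therefore involves two tasks. To separate them we need an invariant, and to identify them we need a route. This paper is mostly about finding routes.

Ragone [Ra] assigned an index in $H^2(G,U(1))$ to each symmetric gapped ground state of a spin chain with a compact Lie symmetry $G$. He showed that the collection of these indices is an invariant of a symmetry protected topological (SPT) phase, and used it to separate the $SO(n)$ AKLT chain from the dimerized phase. He also conjectured a converse: two $G$-invariant interactions with unique gapped ground states and equal indices are joined by a smooth, uniformly gapped path of $G$-invariant interactions.

The cohomological classification goes back to work on matrix product states [CGW, SPC, DQ]. Matrix product representatives of SPT phases are also the subject of the recent preprint [Ja]. Ogata connected a class of frustration-free Hamiltonians by gapped paths [Og1], and classified split states with a finite symmetry up to an equivalence that does not supply a path of Hamiltonians [Og2]. Kapustin, Sopenko and Yang [KSY] classified short-range entangled states for finite $G$, and Carvalho, De Roeck and Jappens [CDJ] did so for compact $G$. De Roeck, Fraas and Carvalho [DFC] then proved that gapped ground states of finite-range interactions are short-range entangled.

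Together, [CDJ] and [DFC] are the closest earlier work. They classify invariant gapped ground states of finite-range interactions *stably*: one may stack additional chains onto the system, and the deformation may have infinite range. Here we keep the chain fixed, as the conjecture does. This changes the answer.

### 1.1 Outline and Novel Contributions

Section 2 fixes the framework, and Section 3 states the two main results. Theorem 3.2 gives a complete invariant for every $G$ and every on-site representation, with or without symmetry breaking. Theorem 3.3 shows that, for a single ground state, finite range and uniqueness of the ground state can be kept along the path. To our knowledge the latter is new even without symmetry.

Section 4 proves a uniform split property and a mixing estimate for superpolynomially decaying interactions. Section 5 uses them to deform gapped ground states symmetrically into valence bond states. Sections 6 and 7 prove the main theorems.

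Section 8 makes the invariant explicit. Unless a conserved charge is saturated, it consists of a refined cohomology class and a charge profile (Theorem 8.1). Corollary 8.2 gives the exact range of validity of the conjecture. Section 9 returns to the $SO(n)$ chains.

We do not treat interactions with only a fixed power-law decay, and our paths need not be translation invariant. For several ground states, our paths decay superpolynomially but need not have finite range.

## 2 Mathematical Framework

### 2.1 Interactions and symmetry

Each site of $\mathbb Z$ carries $\mathbb C^d$, $d\geq2$, with a continuous unitary representation $U$ of a compact Lie group $G$. We write $\mathcal A$ for the quasi-local algebra, $\mathcal A_X$ for the observables in $X$, $\mathcal H_I$ for the Hilbert space of a finite interval $I$, and $\alpha_g$ for the on-site action. Set
$$\|A\|_{x,k}=\|A\|+\sup_{r\ge0}\,(1+r)^k\operatorname{dist}(A,\mathcal A_{[x-r,x+r]}).$$
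We call $A$ **almost local** if these norms are finite for all $k$. The phrase "almost local at $x$" includes uniformity of the bounds in $x$.

An **interaction** is a family $H=(h_x)_{x\in\mathbb Z}$ of self-adjoint observables with $\|H\|_k:=\sup_x\|h_x\|_{x,k}<\infty$ for all $k$. It acts by $[H,A]=\sum_x[h_x,A]$. It is invariant if each $h_x$ is, and has range $r$ if each $h_x\in\mathcal A_{[x-r,x+r]}$. Telescoping with normalized partial traces gives the usual form
$$H=\sum_I\Phi(I),\qquad \sup_x\sum_{I\ni x}|I|^k\|\Phi(I)\|<\infty\quad\text{for all }k,$$
where $I$ runs over intervals. This rewriting preserves invariance. Maps are applied to interactions term by term, and continuity or smoothness of a family refers to all the norms $\|\cdot\|_k$.

A continuous family of interactions $D_s$ generates a **flow** of automorphisms by $\partial_s\beta_s(A)=\beta_s(i[D_s,A])$, $\beta_0=\mathrm{id}$. The flow is invariant if $D_s$ is. The flow of a constant interaction $H$ is its dynamics $\tau_t$.

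A **layer** is a formal product $u$ of unitaries, called gates, on disjoint intervals of bounded length. It acts on states by $u\cdot\omega=\omega(u^*(\cdot)u)$. Taking logarithms of the gates realizes an invariant layer by an invariant flow.

Throughout, $\epsilon(r)$ denotes any quantity that is $O(r^{-k})$ for every $k$, uniformly in position along the chain.

### 2.2 Gapped ground states and phases

A state $\omega$ is a **ground state** of $H$ if $\omega(A^*[H,A])\geq0$ for all local $A$. It is a **gapped ground state** if, for some $\gamma>0$,
$$\omega(A^*[H,A])\ge\gamma\big(\omega(A^*A)-|\omega(A)|^2\big).\tag{2.1}$$
Equivalently, the GNS Hamiltonian, again written $H$, satisfies $H\ge\gamma(1-|\Omega\rangle\langle\Omega|)$. Such a state is pure. We use this bulk notion of gap throughout, and impose no condition on open finite chains.

**Definition 2.1.** A **gapped system** $(H,\mathcal S)$ is an invariant interaction together with a finite, nonempty, $G$-invariant set of gapped ground states. We require that, for some $\ell$ and $c>0$, distinct members of $\mathcal S$ differ in norm by at least $c$ on every interval of length $\ell$.

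The last condition is automatic for periodic states. The set $\mathcal S$ need not contain all ground states; domain walls, for example, may be left out.

**Definition 2.2.** Two gapped systems are in the **same phase** if they are the endpoints of a family of gapped systems $(H(s),\{\omega^a_s\}_a)$, $0\le s\le1$, such that $H(s)$ is smooth, (2.1) holds with a common $\gamma$, and $s\mapsto\omega^a_s(A)$ is differentiable for every almost local $A$.

A differentiability assumption on the states is customary for bulk gaps [MO].

### 2.3 Locality estimates

**Lemma 2.3.** For every $k$ there are $k'$ and $C$ such that
$$\|[H,A]\|_{x,k}\le C\|H\|_{k'}\|A\|_{x,k+2},\qquad 
\|\beta_t^{\pm1}(A)\|_{x,k}\le C\big(1+|t|\sup_s\|D_s\|_{k'}\big)^{2k}\|A\|_{x,k}.$$

*Proof.* These bounds are standard. For the first, decompose $A$ into pieces supported within distance $2^n$ of $x$ and sum over $n$.

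For the second, rescale time so that $\|D_s\|_{k'}\le1$. Given $r$, approximate $A$ within distance $r/4$ of $x$. Keep only the terms of $D_s$ that lie in $[x-r,x+r]$ and have length at most $\sqrt r$. By the finite-range Lieb–Robinson bound, the truncated evolution of $A$ stays within distance $r/2$ of $x$, up to an error $Cre^{C|t|-c\sqrt r}\|A\|$. The discarded terms meeting that region have total norm $O(r^{-k-1})$ if $k'$ is large, and those meeting $[x-r,x+r]$ have total norm $O(r)$. Duhamel's formula gives the bound for $|t|\le c'\sqrt r$. For larger $|t|$ it is trivial. ∎

If $\partial_tv_t=iv_tX_t$ with $X_t$ self-adjoint and $v_0=1$, then replacing $X_t$ by local approximants gives
$$\|v_t\|_{x,k}\le1+C|t|\sup_{|t'|\le|t|}\|X_{t'}\|_{x,k}.\tag{2.2}$$

Given $\gamma$, fix an even real Schwartz function $w$ with $\int w=1$ and Fourier transform supported in $(-\gamma,\gamma)$. For a gapped ground state, $\int w(t)e^{itH}dt=|\Omega\rangle\langle\Omega|$. Put $\tilde w(t)=\int_{-\infty}^tw-\mathbf 1_{t>0}$, which is odd and rapidly decaying, and $\mathcal I(A)=\int\tilde w(t)\tau_t(A)\,dt$. Integration by parts gives
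$$A-\int w(t)\tau_t(A)\,dt=i[H,\mathcal I(A)].\tag{2.3}$$

We also need the clustering theorem [HK, NS] in the following form.

**Lemma 2.4.** Let $\omega$ be a gapped ground state. If a bounded operator $B$ on its GNS space commutes with $\mathcal A_{[x-r,x+r]}$, then
$$|\langle\Omega,BA\Omega\rangle-\langle\Omega,B\Omega\rangle\,\omega(A)|\le C_k(1+r)^{-k}\|B\|\|A\|_{x,k+4}.$$

*Proof.* Let $\chi$ be smooth, equal to $0$ below $\gamma/2$ and to $1$ above $\gamma$. There is a bounded, rapidly decaying $f$ with $\int f(t)e^{itE}dt=\chi(E)/E^2$. The operator $A^+=\int f(t)\tau_t([H,[H,A]])\,dt$ satisfies $A^+\Omega=(A-\omega(A))\Omega$ and $(A^+)^*\Omega=0$. The left side of the claim is therefore $|\langle\Omega,[B,A^+]\Omega\rangle|$, and Lemma 2.3 applies. ∎

## 3 Edge Representations and the Classification

Let $\omega$ be a gapped ground state with stabilizer $G_\omega$. Proposition 4.1 below shows that its GNS space factorizes as $\mathcal H_{\le x}\otimes\mathcal H_{>x}$ at every cut, with $\mathcal H_{\le y}=\mathcal H_{\le x}\otimes\mathcal H_{(x,y]}$.

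The representation of $G_\omega$ that implements $\alpha$ and fixes $\Omega$ factorizes as $R_{\le0}\otimes R_{>0}$. Here $R_{\le0}$ is a continuous projective representation [Ra, CDJ]. A Borel choice of its phases makes it a multiplier representation. This one choice fixes the phases at all cuts through
$$R_{\le y}=R_{\le x}\otimes U^{\otimes(y-x)}.\tag{3.1}$$

Let $E_x\subset\mathcal H_{\le x}$ be the eigenspace of the reduced density matrix $\rho_{\le x}$ for its largest eigenvalue $\lambda_x$. It is a finite-dimensional subrepresentation of $R_{\le x}$. We call the $E_x$ the **edge representations** of $\omega$.

**Definition 3.1.** Let $\omega,\omega'$ have the same stabilizer and edge representations $E_x,F_x$. They are **linked** if the phases can be chosen so that the two multipliers coincide and, for some $\ell$,
$$\operatorname{Hom}_{G_\omega}(F_{x+\ell},E_x\otimes U^{\otimes\ell})\ne0,\qquad 
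\operatorname{Hom}_{G_\omega}(E_{x+\ell},F_x\otimes U^{\otimes\ell})\ne0\qquad\text{for all }x.\tag{3.2}$$

In words, each sequence can be reached from the other by adding a bounded number of physical spins.

**Theorem 3.2.** For gapped systems $(H_0,\mathcal S_0)$ and $(H_1,\mathcal S_1)$ the following are equivalent.

1. They are in the same phase.
2. There is an invariant flow $\beta$ with $\mathcal S_1=\mathcal S_0\circ\beta_1$.
3. There is a $G$-equivariant bijection $\mathcal S_0\to\mathcal S_1$ under which every state is linked to its image.

**Theorem 3.3.** Suppose that these conditions hold and that each $\mathcal S_i$ consists of one state. Then the path can be chosen so that:

- every $H(s)$ is a multiple of $H_0$ or $H_1$ plus an interaction of range at most $r$, with $r$ independent of $s$;
- $H(s)$ has exactly one ground state for $0<s<1$.

In particular, finite-range endpoints with unique ground states are joined by a path with both properties.

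## 4 Gapped Ground States Are Uniformly Split

For finite-range interactions, the next result follows from [Ha, Ma]. We adapt the polynomial method of [AKLV] and the truncation of [KS] so that they work directly in the GNS representation. See [LYZZ] for an infinite-volume version of [KS].

**Proposition 4.1.** The GNS representation of a gapped ground state is, at every cut, a tensor product of irreducible representations of the two half-chains. Moreover $\lambda:=\inf_x\lambda_x>0$, and hence $\dim E_x\le1/\lambda$.

*Proof.* We treat the cut at $0$ with constants that do not depend on this choice. Let $r$ be large and even, and put $q=r^4$. Let $\Lambda$ consist of $q$ blocks of length $r$, half on each side of the cut. Write $\mathcal M_X$ for the weak closure of $\mathcal A_X$. These algebras are factors, since the GNS representation is irreducible.

**A bounded Hamiltonian.** Delete from $H$ the terms $\Phi(I)$ that meet $\Lambda$ and have $|I|>r$. Their total norm is $\epsilon(r)$. Call the result $H'$.

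Deleting all terms that meet $\Lambda$ leaves a semibounded operator whose unitary group normalizes the algebras $\mathcal M_\pm$ of the two components of $\Lambda^c$. The Borchers–Arveson theorem [BR, Theorem 3.2.46] says that such dynamics have nonnegative generators $H_\pm$ affiliated with $\mathcal M_\pm$. By irreducibility, up to a constant,
$$H'=T+V,\qquad T=H_-+H_\Lambda+H_+.$$
Here $H_\Lambda$ collects the remaining terms inside $\Lambda$, and $V$ those crossing its ends, so $\|V\|\le C$. Shift the three commuting summands of $T$ to have spectral infimum zero. Nonzero projections in commuting factors have nonzero product, so $T$ also has infimum zero.

Let $T_r=\min(H_-,r)+H_\Lambda+\min(H_+,r)$ and $H''=T_r+V$. With $b=2\|V\|+1$, the resolvents $(T+b)^{-1}$ and $(T_r+b)^{-1}$ differ by at most $1/r$. The Neumann series then gives
$$\|(H'+b)^{-1}-(H''+b)^{-1}\|\le4/r.$$
The ground energy of $H'$ lies in $[-\|V\|,\|V\|]$. Thus, for large $r$, $H''$ has a simple lowest eigenvalue with gap at least $\gamma/2$, and its ground vector $\Omega''$ tends to $\Omega$ as $r\to\infty$.

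Let $P$ project onto $\Omega''$. Since $\|H''\|\le Cqr$, a rescaled Chebyshev polynomial $Z$ in $H''$ of degree $m=q^2$ satisfies
$$Z\Omega''=\Omega'',\qquad \|Z-P\|\le\eta:=2e^{-cm/\sqrt{qr}}=2e^{-cr^{11/2}}.$$

**The Schmidt rank of $Z$.** The rank of an operator across a cut is the least number of products of a left and a right operator whose sum it is. Write $H''=k_0+\sum_{i=1}^{q-1}k_i$, where $k_i$ collects the terms crossing the $i$th interior block boundary. Each $k_i$, $i\ge1$, has rank at most $d^{2r}$ across that boundary.

For $n\le m$ expand $(k_0+\sum z_ik_i)^n=\sum_{\mathbf a}z^{\mathbf a}f_{\mathbf a}$. Each multi-index $\mathbf a$ has an entry $a_i\le2q$. Fix the variables other than $z_i$. Then $k_0+\sum_{j\ne i}z_jk_j=A+B$, with $A$ and $B$ on opposite sides of boundary $i$. The coefficient of $z_i^{a_i}$ is a linear combination of at most $(m+1)^{4q+2}$ words
$$A^{j_0}B^{l_0}\,k_i\,A^{j_1}B^{l_1}\cdots k_i\,A^{j_{a_i}}B^{l_{a_i}},$$
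each of rank at most $d^{4qr}$.

Evaluating the other variables at roots of unity expresses $f_{\mathbf a}$ through at most $(m+1)^q$ such coefficients. Moving the cut to $0$ costs a factor $d^{2qr}$, and there are at most $(m+1)^q$ pairs $(n,\mathbf a)$. Hence $Z$ has rank $\mathsf D\le e^{Cr^5}$ across $0$. In particular $\mathsf D\eta\to0$.

**A product vector.** Let $\mathcal C$ be the $C^*$-algebra generated by $\mathcal M_{\le0}$ and $\mathcal M_{>0}$. It is irreducible and contains $P$, so it contains the compact operators. Commuting factors generate their algebraic tensor product, and so $\mathcal C$ maps onto their minimal tensor product. Product functionals therefore extend to $\mathcal C$ with the product norm, and products of pure states are pure.

Using an Auerbach basis of the left factors, write $Z=\sum_{i\le\mathsf D}A_iB_i$ with $\|A_i\|=1$ and with dual functionals of norm one. Some $B_i$ has norm at least $1/\mathsf D$. Thus there are functionals $f,f'$ of norm one with
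$$|(f\otimes f')(P)|\ge1/\mathsf D-\eta\ge1/(2\mathsf D).$$
Each of $f,f'$ is a combination of states whose coefficients have total modulus at most $2$. So some product state is at least $1/(8\mathsf D)$ on $P$. Maximizing in each factor in turn, we may take both factors pure.

A pure state of $\mathcal C$ that does not vanish on the compacts is given by a vector $\xi$. Restricting it to $\mathcal A$ proves the factorization, and $\xi$ is a product vector. The vector $Z\xi/\langle\Omega'',\xi\rangle$ has Schmidt rank at most $\mathsf D$ and lies within $\eta\sqrt{8\mathsf D}$ of $\Omega''$. For one sufficiently large $r$ it lies within $1/2$ of $\Omega$. Hence $\lambda_0\ge3/(4\mathsf D)$. ∎

The following estimate was proved in [DFC] for finite range, using Hastings' factorization. We derive it from a two-copy argument.

**Proposition 4.2.** For $x<y$, let $\rho_{\le x,>y}$ be the reduced density matrix of a gapped ground state outside $(x,y]$. Then
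$$\|\rho_{\le x,>y}-\rho_{\le x}\otimes\rho_{>y}\|_1\le\epsilon(y-x).$$

*Proof.* The vector $\Psi=\Omega\otimes\Omega$ is a gapped ground state of the doubled interaction $H^{(2)}$. Let $\Xi$ swap the two copies of $\mathcal H_{\le m}$, where $m$ is the midpoint of $(x,y]$. Up to a constant, $\Xi H^{(2)}\Xi=H^{(2)}+V$ with $V$ almost local at $m$. Therefore
$$\langle\Xi\Psi,\Psi\rangle\,\Xi\Psi=B\Psi,\qquad B=\int w(t)\,e^{it\,\Xi H^{(2)}\Xi}e^{-itH^{(2)}}dt.$$
By Lemma 2.3 and (2.2), $B$ is almost local at $m$. Since $\langle\Xi\Psi,\Psi\rangle=\operatorname{Tr}\rho_{\le m}^2\ge\lambda^2$, we get $\Xi\Psi=B'\Psi$ with $B'$ almost local at $m$.

Let $A$ act on the first copy outside $(x,y]$, with $\|A\|\le1$. Then
$$\operatorname{Tr}\big((\rho_{\le x}\otimes\rho_{>y})A\big)=\langle\Xi\Psi,A\,\Xi\Psi\rangle=\langle\Psi,AB'^*B'\Psi\rangle+\epsilon(y-x).$$
By Lemma 2.4 and $\|B'\Psi\|=1$, the right side is $\langle\Omega,A\Omega\rangle+\epsilon(y-x)$. ∎

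## 5 Gapped Ground States Are Dressed Valence Bond States

Fix a gapped system with states $\omega^a$, $a\in\mathcal S$. We omit the superscript when only one state is involved. Cutting a state with local unitaries is an idea from [KSY, DFC]. We will retain the leading Schmidt space at each cut, which allows the unitaries to be invariant without auxiliary spins.

### 5.1 Bonds and isometries

Let $P_x$ project onto $E_x$, and let $P'_x$ project onto its Schmidt partner in $\mathcal H_{>x}$. Divide both by $(\lambda_x\dim E_x)^{1/2}$ to obtain $p_x$ and $p'_x$. The **bond**
$$\psi_x=p_x\Omega=p'_x\Omega=(\dim E_x)^{-1/2}\sum_ie_i\otimes\bar e_i$$
is a maximally entangled unit vector. It identifies the partner space with the conjugate representation $\bar E_x$.

The group $G$ acts on the direct sum of the GNS spaces, permuting the $\Omega^a$. Each of the unitaries between summands factorizes at every cut as in (3.1). Hence $G$ permutes the $\psi^a_x$, and it acts linearly on
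$$M_{xy}=\bigoplus_{a\in\mathcal S}\bar E_x^a\otimes E_y^a,$$
where the choices of phase cancel.

**Lemma 5.1.** For $a\ne b$ and any interval $I$ there is a projection $T\in\mathcal A_I$ with $\omega^a(1-T)+\omega^b(T)\le\epsilon(|I|)$.

*Proof.* Choose on the order of $\sqrt{|I|}$ windows of fixed length, at mutual distance at least $\sqrt{|I|}$. In each, choose a projection whose expectation in $\omega^a$ exceeds that in $\omega^b$ by a fixed amount. By Proposition 4.2, the joint law of these projections in either state is within $\epsilon(|I|)$ of a product law. Threshold their sum and apply Hoeffding's inequality. ∎

For unit vectors $\xi^a,\xi^b$ in the two GNS spaces,
$$\big\|\operatorname{Tr}_I|\xi^a\rangle\langle\xi^b|\big\|_1\le\|(1-T)\xi^a\|+\|T\xi^b\|.\tag{5.1}$$

Define an intertwiner $J_{xy}:M_{xy}\to\mathcal H_{(x,y]}$ on each summand by
$$J_{xy}(\bar e\otimes f)=(\lambda_x\lambda_y)^{-1/2}\big(\langle e|\otimes1\otimes\langle\bar f|\big)\Omega.$$
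Proposition 4.2 controls the diagonal blocks of $J_{xy}^*J_{xy}$, and (5.1) controls the others. Thus $\|J_{xy}^*J_{xy}-1\|\le\epsilon(y-x)$. For $y-x\ge\ell_0$, say, the polar part
$$W_{xy}:M_{xy}\to\mathcal H_{(x,y]}\tag{5.2}$$
is an isometric intertwiner within $\epsilon(y-x)$ of $J_{xy}$.

Let $W_{xyz}:M_{xz}\to\mathcal H_{(x,z]}$ be the isometric intertwiner that inserts $\psi^a_y$ in the $a$th summand and then applies $W_{xy}\otimes W_{yz}$. From now on $L$ is large and even, and $\approx$ means equality up to $\epsilon(L)$ in norm.

**Lemma 5.2.** There are invariant unitaries $u_y=u^L_y$ on $(y-L/2,y+L/2]$ with $u_y\Omega^a\approx\psi^a_y$ for all $a$. If $y-x\geq L$ and $z-y\ge L$, then
$$u_yW_{xz}\approx W_{xyz}.\tag{5.3}$$

*Proof.* For a contraction $A$ on $\mathcal H_{\le y-L/4}$, Proposition 4.2 gives
$$\langle e_j,Ae_i\rangle=\lambda_y^{-1}\big\langle\Omega,(A\otimes|\bar e_j\rangle\langle\bar e_i|)\Omega\big\rangle\approx\delta_{ij}\langle\Omega,A\Omega\rangle.$$
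The same holds on the right. So, outside $(y-L/4,y+L/4]$, the marginal of $\psi_y$ is within $\epsilon(L)$ in trace norm of the product of the half-chain marginals of $\Omega$, and hence of the marginal of $\Omega$.

Put $I=(y-L/2,y+L/2]$, and regard the invariant vectors $\Psi=\bigoplus\Omega^a$ and $\Psi'=\bigoplus\psi^a_y$ as elements of $\mathcal H_I\otimes\mathcal K$. We have just compared the diagonal blocks of their marginals on $\mathcal K$. The off-diagonal blocks are $\epsilon(L)$ by (5.1), with $T$ supported in $(y+L/4,y+L/2]$.

The operator $X=\operatorname{Tr}_{\mathcal K}|\Psi'\rangle\langle\Psi|$ is invariant, so $X=u_y|X|$ with $u_y$ an invariant unitary. By Uhlmann's theorem, $\langle\Psi',u_y\Psi\rangle=\operatorname{Tr}|X|$ is the fidelity of the two marginals. Hence $u_y\Psi\approx\Psi'$.

Finally, the definitions give
$$p_xp'_z\Omega=(1\otimes J_{xz}\otimes1)(\psi_x\otimes\psi_z),$$
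$$p_xp'_z\psi_y=(1\otimes J_{xy}\otimes J_{yz}\otimes1)(\psi_x\otimes\psi_y\otimes\psi_z).$$
Since $u_y$ commutes with $p_xp'_z$, it maps the first vector approximately to the second. The bonds $\psi_x,\psi_z$ are maximally entangled and of bounded dimension, so (5.3) follows. ∎

**Lemma 5.3.** If $V,V':M\to\mathcal H_I$ are isometric intertwiners, there is an invariant unitary $u$ with $uV=V'$. If $\|V-V'\|$ is small, we may take $\|u-1\|\le C\|V-V'\|$.

*Proof.* The orthogonal complements of the two ranges are isomorphic representations. For the second claim take the polar part of $V'V^*+(1-V'V'^*)(1-VV^*)$. ∎

### 5.2 Passing from one scale to the next

Define the **valence bond state** $\nu^a_L$ by placing $\psi^a_x$ at each cut $x\in L\mathbb Z$ and applying $W_{x,x+L}$ in each block. Let $u^L$ be the layer of gates $u^L_y$, $y\in L\mathbb Z$, and set
$$\omega^a_L=(u^L)^*\cdot\nu^a_L.$$

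**Proposition 5.4.** There is an invariant flow with smooth generator $D_s$ such that $\omega^a=\omega^a_L\circ\beta_1$ for every $a$, and $\sup_s\|D_s\|_k\le\epsilon(L)$ for every $k$.

*Proof.* Call a layer *small* if its gates are invariant, have length $O(L)$, and are within $\epsilon(L)$ of $1$. Write $u^L=u_{\rm e}u_{\rm o}$, separating the even and odd multiples of $L$.

Apply (5.3) at the midpoint of each block of length $2L$. By Lemma 5.3, there is a small layer $m$ with
$$u_{\rm o}^*\cdot\nu_L=m\cdot\nu_{2L}.$$

Next let $t=u_{\rm e}(u^{2L})^*$, a layer with gates $t_y$ at $y\in2L\mathbb Z$. Take $x=y-2L$ and $z=y+2L$. Relation (5.3) holds for both $u^L_y$ and $u_y^{2L}$, so $t_yW_{xyz}\approx W_{xyz}$. Split $t=t't''$ according to the parity of $y/2L$. Within each factor the intervals $(x,z]$ are disjoint. Lemma 5.3 gives small layers $m',m''$ with $t'\cdot\nu_{2L}=m'\cdot\nu_{2L}$ and $t''\cdot\nu_{2L}=m''\cdot\nu_{2L}$.

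We have $\omega_L=u_{\rm e}^*m\cdot\nu_{2L}$ and $\omega_{2L}=u_{\rm e}^*t\cdot\nu_{2L}$. Therefore, for all $a$ simultaneously,
$$\omega^a_{2L}=u_{\rm e}^*\,(t'm''t'^*)\,m'\,m^*\,u_{\rm e}\cdot\omega^a_L.$$
This is a product of three conjugates of small layers. Each is generated by an invariant interaction of range $O(L)$ whose terms have norm $\epsilon(L)$.

Perform these steps at the scales $2^nL$, $n\ge0$, in consecutive time intervals of length $2^{-n-1}$, with smooth switching. Since $\epsilon(2^nL)$ beats every power of $2^nL$, the resulting generator is smooth on $[0,1]$ and satisfies the stated bound.

It remains to check that $\omega_L\to\omega$ on local observables. By (5.3), the restriction of $\omega_L$ to $(-L/2,L/2]$ is within $\epsilon(L)$ of that of $p_{-L}p'_L\Omega\approx u_{-L}u_L\Omega$. The last two unitaries act outside this interval. ∎

### 5.3 A parent Hamiltonian

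Let $\varphi$ denote both the product state $|0\rangle^{\otimes\mathbb Z}$ and its vector. Put $N_I=\sum_{x\in I}(1-|0\rangle\langle0|_x)$, $N=N_{\mathbb Z}$, and $\mathbb E_I=\mathrm{id}_I\otimes\varphi_{I^c}$. For interactions with ground state $\varphi$, an inequality such as $H\ge cN$ refers to their GNS quadratic forms on local vectors.

**Lemma 5.5.** Let $\mathcal S=\{\omega\}$. There is an automorphism $\kappa$, made of three layers with gates of length $L$, such that $\omega_L=\varphi\circ\kappa$. It need not be invariant. There is also an invariant interaction $K$, whose terms are projections of range $O(L)$ with zero expectation in $\omega_L$, such that
$$\kappa(K)\ge N/L,\qquad\kappa(K)\ge1-|\varphi\rangle\langle\varphi|.$$

*Proof.* The first layer is $u^L$. The second turns each $W_{x,x+L}$ into a product of embeddings of $\bar E_x$ and $E_{x+L}$ into the two halves of the block. This is possible once $d^{L/2}\ge1/\lambda$. The third rotates each bond to $|0\cdots0\rangle$ on the cell $(y-L/2,y+L/2]$.

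For $y\in L\mathbb Z$, let $\Pi_y$ be the support projection of $\nu_L$ on $(y-L,y+L]$, and let the terms of $K$ be $(u^L)^*(1-\Pi_y)u^L$. Pull the projection $1-|0\cdots0\rangle\langle0\cdots0|$ of the cell at $y$ back through the last two layers. The result is supported in $(y-L,y+L]$ and has zero expectation in $\nu_L$, so it is at most $1-\Pi_y$. Summing over $y$ gives both inequalities. ∎

Taking $G$ trivial, every gapped ground state thus has the form
$$\omega=\varphi\circ\theta,\qquad\theta=\kappa\circ\beta_1,\tag{5.4}$$
where $\theta^{\pm1}$ preserve almost locality. This is the superpolynomial counterpart of the main theorem of [DFC].

## 6 Linking Is a Complete Invariant

We now prove Theorem 3.2.

**From (1) to (2).** This is automorphic equivalence [BMNS, MO, BTW], for which (5.4) gives a short proof. Fix $s\in(0,1)$, one of the states $\omega_s=\varphi\circ\theta$, and a self-adjoint almost local $A$. The observable $\hat A=\int w(t)\tau^s_t(A)\,dt-\omega_s(A)$ annihilates $\Omega_s$.

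Telescoping with the maps $\mathbb E_{[-r,r]}$ writes $\theta(\hat A)=\sum_rY_r$, where $Y_r\in\mathcal A_{[-r,r]}$ annihilates $\varphi$ and has norm $\epsilon(r)$. Thus $\pm\hat A\le B$, where
$$B=\theta^{-1}\Big(\sum_r\|Y_r\|N_{[-r,r]}\Big)$$
is positive and almost local, with $\omega_s(B)=0$. The function $s'\mapsto\omega_{s'}(B)$ has a minimum at $s$, so $\dot\omega_s(\hat A)=0$.

Now use (2.3), differentiate the identity $\omega_s([H(s),\cdot\,])=0$, and use that $\tilde w$ is odd:
$$\dot\omega_s(A)=-\omega_s\big(i[\dot H(s),\mathcal I_s(A)]\big)=\omega_s\big(i[D_s,A]\big),\qquad D_s=\mathcal I_s(\dot H(s)).\tag{6.1}$$
The interaction $D_s$ is invariant, continuous in $s$, and the same for all the states. Its flow makes $\omega^a_s\circ\beta_s^{-1}$ constant.

**From (2) to (3).** The map $\omega\mapsto\omega'=\omega\circ\beta_1$ is an equivariant bijection. If $(\pi,\Omega)$ is the GNS representation of $\omega$, we use $(\pi\circ\beta_1,\Omega)$ for $\omega'$.

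Let $\beta^x$ be the flow with the terms crossing the cut $x$ deleted. Then $\beta_s=\operatorname{Ad}v_x(s)\circ\beta^x_s$, where $v_x(s)$ is invariant and, by (2.2), almost local at $x$. The operators $v_x(s)R_{\le x}v_x(s)^*$ implement the half-chain symmetry in $\pi\circ\beta_s$, with the original multiplier.

These choices satisfy (3.1) up to a character of $G_\omega$, for each pair of cuts. That character is trivial at $s=0$ and continuous in $s$ in the supremum norm. Distinct characters are uniformly separated, so it is trivial for all $s$.

With $v=v_x(1)$, we may therefore identify $F_x$ with the leading Schmidt space of $v^*\Omega$ in $\mathcal H_{\le x}$. Let $\tilde P$ and $\tilde P'$ project onto it and onto its partner. Approximate $v$ within distance $\ell/2$ of $x$ and apply Proposition 4.2:
$$\|P_{x-\ell}\tilde Pv^*\Omega\|^2=\langle\Omega,v\tilde P'P_{x-\ell}v^*\Omega\rangle
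=\|P_{x-\ell}\Omega\|^2\,\|\tilde P'v^*\Omega\|^2+\epsilon(\ell).$$
By Proposition 4.1 for both states, this is positive for large $\ell$, uniformly in $x$. So $P_{x-\ell}$ is a nonzero intertwiner $F_x\to E_{x-\ell}\otimes U^{\otimes\ell}$. Exchanging the two states replaces $v$ by $v^*$ and keeps the same phases. This gives the other half of (3.2).

**From (3) to (1).** We create pairs of interfaces between the two valence bond states and then remove them in the other pairing. This picture of a gapped path is familiar in physics; see for example [JFTV].

Label both sets of states by $a$. By (5.2), $E_x\otimes U^{\otimes n}$ contains $E_{x+n}$ for $n\ge\ell_0$, and likewise for $F$. Hence (3.2) persists for every sufficiently large length $L$. Fix such an $L$, measure cuts in units of $L$, and write $\mathcal H_j$ for the block between cuts $j$ and $j+1$.

Choose one $a$ in each $G$-orbit, with stabilizer $G_a$. Condition (3.2) supplies $G_a$-invariant unit vectors
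$$\eta\in E_1\otimes\mathcal H_1\otimes\bar F_2,\qquad\eta'\in F_4\otimes\mathcal H_4\otimes\bar E_5.$$
Define an isometry $\bar E_0\otimes E_6\to\mathcal H_0\otimes\dots\otimes\mathcal H_5$ by
$$\bar e\otimes f\longmapsto\big(W^E_{01}\otimes1\otimes W^F_{23}\otimes W^F_{34}\otimes1\otimes W^E_{56}\big)\big(\bar e\otimes\eta\otimes\psi^F_3\otimes\eta'\otimes f\big).$$
These maps are $G_a$-equivariant, so they extend to a $G$-intertwiner on $M^E_{06}$. The extension is isometric, because the images of distinct summands are already orthogonal in the first block.

Repeat the construction with period six. By Lemma 5.3, one invariant layer replaces the original six-block isometries of the $E$ states by these new ones.

Now regroup the resulting states into blocks $3,\dots,8$ and their translates. The groups are joined by $F$ bonds. Each group carries an intertwiner of the corresponding space $M^F$, which is again isometric because of its first block. A second invariant layer therefore produces the $F$ valence bond states.

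Including the layers $u^L$ of both systems, we have joined their approximants $\omega^a_L$ by four invariant layers. With Proposition 5.4, we obtain a smooth invariant flow $\beta$ carrying $\mathcal S_0$ to $\mathcal S_1$.

We finish as in [Na]. First follow the gapped systems $(\beta_s^{-1}(H_0),\mathcal S_0\circ\beta_s)$; the states remain uniformly distinguishable by Lemma 2.3. Then interpolate linearly between $\beta_1^{-1}(H_0)$ and $H_1$. Since (2.1) is linear in $H$, the members of $\mathcal S_1$ remain gapped ground states. A reparametrization makes the concatenated path smooth. ∎

## 7 Paths of Finite Range

We will show that the straight segment from $H$ to the interaction $K$ of Lemma 5.5 is gapped. We cannot simply perturb $H$, whose gap need not be stable. At parameter $s$, however, the error to be controlled is $s\,\epsilon(L)$, while $sK$ charges at least $s/L$ for each excitation. The stability method of [BHM] then applies uniformly in $s$.

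**Lemma 7.1.** If $\varphi$ is a gapped ground state of $H$ and $H\ge cN$ with $c>0$, then $\varphi$ is the only ground state of $H$.

*Proof.* Let $\eta$ be a ground state and $\Lambda$ a finite interval. Set $\eta'=\varphi_\Lambda\otimes\eta_{\Lambda^c}$ and $\eta''=\eta_\Lambda\otimes\varphi_{\Lambda^c}$. Sum the ground state inequality over $A=|\varphi_\Lambda\rangle\langle i|$, with $i$ in an orthonormal basis of $\mathcal H_\Lambda$. This gives $\sum_x(\eta'-\eta)(h_x)\ge0$. Hence
$$c\,\eta(N_\Lambda)\le\sum_x(\eta''-\varphi)(h_x)\le\sum_x(\eta'+\eta''-\eta-\varphi)(h_x).$$
The last functional vanishes on $\mathcal A_\Lambda$ and on $\mathcal A_{\Lambda^c}$, so the sum is bounded independently of $\Lambda$.

Thus $\eta$ has a finite expected number of excitations and is a density matrix in the GNS representation of $\varphi$. Ground states form a face of the state space, so each vector in the spectral decomposition of this density matrix defines a ground state. By irreducibility, such a vector lies in $\ker H=\mathbb C\varphi$. ∎

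**Lemma 7.2.** Let $Y=(y_x)$ be an interaction whose terms lie in $\mathcal A_\Lambda$, with $\Lambda$ a finite interval, and have summable norms. If $\varphi$ is an eigenvector of $\sum_xy_x$, then
$$\pm\sum_x\big(y_x-\varphi(y_x)\big)\le C\|Y\|_4N_\Lambda,$$
with $C$ independent of $\Lambda$.

*Proof.* Decompose a vector $v\perp\varphi$ orthogonally as $\sum_Iv_I\otimes\varphi_{\Lambda\setminus I}$, according to the smallest interval $I$ containing the excited sites. Define the linear map $\Gamma(v)=\sum_I|v_I\rangle\langle\varphi_I|\otimes1$. Then $\Gamma(v)\varphi=v$ and $\Gamma(v)^*\varphi=0$.

Telescoping with $\mathbb E_{[x-r,x+r]}$ gives $y_x-\varphi(y_x)=\sum_ry_{x,r}$, with $\varphi(y_{x,r})=0$ and $\|y_{x,r}\|\le C(1+r)^{-4}\|Y\|_4$. Put
$$\tilde y_{x,r}=y_{x,r}-\Gamma(y_{x,r}\varphi)-\Gamma(y_{x,r}\varphi)^*.$$
The subtracted terms sum to zero, because $\varphi$ is an eigenvector. Each $\tilde y_{x,r}$ is self-adjoint, is supported in $[x-r,x+r]\cap\Lambda$, and annihilates $\varphi$. By Cauchy–Schwarz its norm is at most $(4r+3)\|y_{x,r}\|$. Hence
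$$\pm\tilde y_{x,r}\le C(1+r)^{-3}\|Y\|_4\,N_{[x-r,x+r]\cap\Lambda}.$$
Sum over $x$ and $r$. ∎

**Proposition 7.3.** Let $(H,\{\omega\})$ be a gapped system and $\gamma_*=\min(\gamma,1)$. For large $L$ and $0<s\le1$, the interaction $H_s=(1-s)H+sK$ has exactly one ground state $\omega_s$, with gap at least $3\gamma_*/4$. With $\omega_0=\omega$, the function $s\mapsto\omega_s(A)$ is smooth on $[0,1]$ for every almost local $A$.

*Proof.* With $\theta$ as in (5.4), write
$$\theta(H_s)=X_s+sV,\qquad X_s=(1-s)\theta(H)+s\kappa(K),\qquad V=\kappa\big(\beta_1(K)-K\big).$$
By Lemma 2.3 and Proposition 5.4, each $\|X_s\|_k$ is bounded by a power of $L$, while $\|V\|_k\le\epsilon(L)$. The state $\varphi$ is a ground state of $X_s$, and
$$X_s\ge\gamma_*(1-|\varphi\rangle\langle\varphi|),\qquad X_s\ge sN/L.\tag{7.1}$$

**Finite volumes.** For an interaction $Y$ and a finite interval $\Lambda$, let $Y^\Lambda$ have terms $\mathbb E_\Lambda y_x-\varphi(y_x)$. This at most doubles the norms $\|\cdot\|_k$, and the terms are summable. The sum $X_s^\Lambda$ is the compression of the GNS Hamiltonian to $\mathcal H_\Lambda\otimes\varphi_{\Lambda^c}$, so it inherits (7.1).

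Consider $Z_t=X_s^\Lambda+tsV^\Lambda$. Suppose that it has a simple lowest eigenvalue with gap at least $\gamma_*/2$ for $t\le t_0$. By the finite-dimensional case of (6.1), its ground state is $\varphi\circ\beta^\Lambda_t$, where the generator of $\beta^\Lambda$ is $s\,\mathcal I_t(V^\Lambda)$.

The bounds of Lemma 2.3 are polynomial in the interaction norms. Hence all norms of this generator are at most $s\,\epsilon(L)$. The same is then true of
$$Y_t=\beta_t^\Lambda(Z_t)-X^\Lambda_s.$$
Since $\varphi$ is an eigenvector of $Y_t$, Lemma 7.2 and (7.1) give
$$\pm(Y_t-\varphi(Y_t))\le s\,\epsilon(L)N_\Lambda\le\tfrac14X_s^\Lambda$$
for large $L$, independently of $s$, $t$ and $\Lambda$. Thus
$$\beta^\Lambda_t(Z_t)-\varphi(Y_t)\ge\tfrac34X^\Lambda_s.\tag{7.2}$$
The gap at $t_0$ is therefore at least $3\gamma_*/4$. By continuity, the argument extends to $t=1$.

**The infinite chain.** Bounded sets for $\|\cdot\|_{x,1}$ are precompact in norm. So, along a subsequence $\Lambda\nearrow\mathbb Z$, the automorphisms $(\beta_1^\Lambda)^{\pm1}$ converge pointwise to automorphisms $\vartheta^{\pm1}$ with the same locality bounds. Dominated convergence in (7.2) gives, for local $A$,
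$$\varphi\big(A^*[\vartheta\theta(H_s),A]\big)\ge\tfrac34\varphi\big(A^*[X_s,A]\big).$$
Hence $\omega_s=\varphi\circ\vartheta\circ\theta$ is a ground state of $H_s$ with the stated gap. For $s>0$ it is the only one, by (7.1) and Lemma 7.1.

By uniqueness, the ground states of $\theta(H_s)^\Lambda$, extended by $\varphi$ outside $\Lambda$, converge to $\omega_s\circ\theta^{-1}$ without passing to a subsequence. At $s=0$ they equal $\varphi$. They satisfy (6.1) in the variable $s$. By Lemma 2.3 and Duhamel's formula, the generator there and all its $s$-derivatives are bounded uniformly in $\Lambda$. So are all $s$-derivatives of the expectation of an almost local observable, and smoothness passes to the limit. ∎

*Proof of Theorem 3.3.* Choose one large $L$ for both endpoints, with parent interactions $K_0$ and $K_1$. Concatenate four paths:

1. the segment from $H_0$ to $K_0$;
2. conjugation of $K_0$ by the flow of the four invariant layers from Section 6, ending at an interaction $K_0'$;
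3. the segment from $K'_0$ to $K_1$;
4. the segment from $K_1$ to $H_1$.

Proposition 7.3 handles the first and last. The second preserves the gap and uniqueness, and has range $O(L)$. The endpoints of the third share a gapped ground state, which remains the only ground state by Lemmas 5.5 and 7.1. Finally, reparametrize smoothly. ∎

## 8 When the $H^2(G,U(1))$ Index Is Complete

In this section the states are $G$-invariant. For a state that breaks the symmetry, replace $G$ by its stabilizer.

Let $\bar G$ be the image of $G$ in $PU(d)$, and $\tilde G$ the preimage of $\bar G$ in $U(d)$. The action $\alpha$ depends only on $\bar G$. So $R_{\le0}$ defines a **refined index**
$$\bar h_\omega\in H^2(\bar G,U(1)).$$
Its pullback to $G$ is the index $h_\omega$ of [Ra], up to the sign coming from our use of the left half-chain.

Let $\mathfrak z$ be the real space of traceless Hermitian matrices $Q$ that commute with $\tilde G$ and satisfy $e^{itQ}\in\tilde G$ for all $t$. It is zero exactly when $\bar G$ has finitely many continuous characters. Put $Q_I=\sum_{x\in I}Q_x$.

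Let $V_i\subset\mathbb C^d$ be the joint eigenspaces of $\mathfrak z$, with eigenvalues $z_i\in\mathfrak z^*$, and let $\Delta$ be the convex hull of the $z_i$. We call $\omega$ **unsaturated** if its charge densities $Q\mapsto\omega(Q_I)/|I|$ lie in a fixed compact subset of the interior of $\Delta$ for all sufficiently long intervals $I$. This is automatic when $\mathfrak z=0$.

**Theorem 8.1.** If $(H,\{\omega\})$ and $(H',\{\omega'\})$ are in the same phase, then
$$\bar h_\omega=\bar h_{\omega'}\qquad\text{and}\qquad\sup_I|\omega(Q_I)-\omega'(Q_I)|<\infty\quad\text{for all }Q\in\mathfrak z.\tag{8.1}$$
If $\omega$ is unsaturated, the converse holds.

*Proof.* Section 6, applied to $\bar G$, shows that an invariant flow preserves the multiplier at the cut $0$. Only terms of its generator that cross an end of $I$ can fail to commute with $Q_I$. So $\|\beta_1(Q_I)-Q_I\|$ is bounded, and (8.1) follows.

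For the converse, choose $E_0$ and $F_0$ with the same multiplier on $\bar G$, and use (3.1) for $\tilde G$. Then $\bar E_x\otimes F_y$ is a linear representation of $\tilde G$ on which a scalar $\zeta$ acts by $\zeta^{y-x}$. We show that, for large $L$, every irreducible constituent of $M=\bar E_x\otimes F_{x+L}$ occurs in $U^{\otimes L}$.

**The weights of $M$ have bounded spread.** Tensor the embedding $\bar E_x\otimes E_{x+\ell_0}\subset U^{\otimes\ell_0}$ with its conjugate. This shows that $E_x\otimes\bar E_x$ is contained in $U^{\otimes\ell_0}\otimes\bar U^{\otimes\ell_0}$, and likewise for $F$. The weights of $M\otimes\bar M$ are therefore bounded uniformly in $x$ and $L$.

**Their mean is the charge.** For a representation of $\tilde G$, let $\mathsf q$ denote the normalized trace of its Hermitian generators. This functional is invariant under conjugation by $\tilde G$, so it is determined by its restriction to $\mathfrak z\oplus\mathbb R1$. It gives the mean of the weights, is additive under tensor products, and changes sign under complex conjugation.

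Let $I=(x,y]$ be long and $Q\in\mathfrak z$. Through $J_{xy}$, every eigenvalue of $Q$ on $\bar E_x\otimes E_y$ has the form $\langle\Omega,BQ_I\Omega\rangle/\langle\Omega,B\Omega\rangle$. Here $B$ is a rank-one projection on the space outside $I$, with $\langle\Omega,B\Omega\rangle\ge\lambda^2/2$. Summing Lemma 2.4 over the sites of $I$ gives
$$\mathsf q(\bar E_x\otimes E_y)(Q)=\omega(Q_I)+O(1).$$
Additivity extends this to short intervals. The same holds for $F$ and $\omega'$, so (8.1) implies that $\mathsf q(\bar E_y\otimes F_y)$ is bounded in $y$. Hence
$$\mathsf q(M)(Q)=\omega(Q_{(x,x+L]})+O(1),\qquad\mathsf q(M)(1)=L.$$

**Removing the charge.** Let $\delta_i=\det V_i$. This character of $\tilde G$ occurs in $U^{\otimes\dim V_i}$, and $\mathsf q(\delta_i)=(\dim V_i)(z_i,1)$. Since $\omega$ is unsaturated, for large $L$ we can write $\mathsf q(M)=\sum_it_i\mathsf q(\delta_i)$ with all $t_i\ge cL$.

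If $\mu$ is an irreducible constituent of $M$, then $\mu_0=\mu\otimes\prod_i\delta_i^{-\lfloor t_i\rfloor}$ has bounded weights. So $\mu_0$ belongs to a finite set independent of $x$ and $L$.

Since $U$ is faithful on $\tilde G$, every irreducible representation occurs in a tensor product of copies of $U$ and $\bar U$. Also $\bar U\otimes\det U\subset U^{\otimes(d-1)}$. Thus there is one integer $b$ such that every $\mu_0\otimes(\det U)^b$ occurs in a tensor power of $U$. As $\det U=\prod_i\delta_i$, so does
$$\mu=\mu_0\otimes(\det U)^b\otimes\prod_i\delta_i^{\lfloor t_i\rfloor-b}$$
once $L$ is large. The action of scalars forces that power to be $L$.

Pulling back to $G$ gives the first half of (3.2), and the second is symmetric. Theorem 3.2 completes the proof. ∎

**Corollary 8.2.** If $\bar G$ has finitely many characters, then $\bar h$ is a bijection from the phases with a unique gapped ground state onto $H^2(\bar G,U(1))$. For arbitrary $G$ and $U$, the index $h\in H^2(G,U(1))$ is a complete invariant of these phases if and only if:

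1. $\bar G$ has finitely many characters, and
2. the pullback $H^2(\bar G,U(1))\to H^2(G,U(1))$ is injective.

*Proof.* When $\mathfrak z=0$, injectivity of $\bar h$ is Theorem 8.1. To realize a given class, take a finite-dimensional projective representation $E$ of $\bar G$ in it. As above, each irreducible constituent of $\bar E\otimes E$, twisted by a common power of $\det U$, occurs in a tensor power of $U$. The character $(\det U)^2$ occurs at least twice in $U^{\otimes2d}$, so the multiplicities can be made arbitrarily large. Hence $\bar E\otimes E\otimes(\det U)^b\subset U^{\otimes db}$ for some $b$.

These embeddings define an invariant valence bond state with bond spaces $E\otimes(\det U)^{bj}$, $j\in\mathbb Z$, and edge representation $E$ at $0$. After grouping blocks, the construction of Lemma 5.5 and Lemma 7.1 make it the unique gapped ground state of an invariant finite-range interaction.

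This proves the first claim. Given (1), it also shows that (2) is necessary and sufficient. If (1) fails, there are at least two spaces $V_i$. For each, take the product of the antisymmetric vectors in consecutive copies of $V_i^{\otimes\dim V_i}$, with a block boundary at $0$. This is the unique gapped ground state of a sum of block projections. These states have trivial index but different densities $z_i$, so they violate (8.1). ∎

**Example 8.3.** The unsaturation hypothesis cannot be dropped. Let $G=U(2)$ act on $\mathbb C^2\oplus\mathbb C$ by $g\oplus1$. Consider the two coverings of the chain by nearest-neighbor singlets in $\mathbb C^2\otimes\mathbb C^2$. They have equal charges and trivial refined index. Their edge representations are
$$E_{2j}={\det}^j,\qquad F_{2j}=\mathbb C^2\otimes{\det}^{j+m},$$
where $m\in\mathbb Z$ is the freedom in the choice of phases. The scalars of $U(2)$ act on $U^{\otimes2\ell}$ with degrees at most $2\ell$. The two conditions in (3.2) therefore require $2m+1\le0$ and $2m+1\ge0$, which is impossible. The states lie in different phases. This is a one-dimensional relative of the fragile phases of [EPW].

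## 9 The $SO(n)$ AKLT Chains Revisited

Let $U$ be the defining representation of $SO(n)$, $n\ge3$. It is irreducible, so $\mathfrak z=0$. For odd $n$ we have $\bar G=SO(n)$. For even $n$ we have $\bar G=PSO(n)$, whose projective classes are the four characters of the center of $Spin(n)$. They are $0$, the class $v$ of the defining representation, and the half-spin classes $s_\pm$, with $2v=0$ and $s_-=s_++v$. The pullback to $SO(n)$ has kernel $\{0,v\}$. Corollary 8.2 gives the following.

**Corollary 9.1.** The $SO(n)$ chain has exactly two phases with a unique gapped ground state when $n$ is odd, and exactly four when $n$ is even. The completeness conjecture of [Ra] holds in the first case and fails in the second.

Now let $n\ge4$ be even. We recall from [Ra] that the $SO(n)$ AKLT interaction has two pure ground states $\omega_\pm$. They are gapped, 2-periodic and $SO(n)$-invariant. They are exchanged by elements of determinant $-1$, and their half-chain representations are multiples of the two half-spin representations. Thus $\omega_\pm$ and the two dimer coverings realize the four refined indices.

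Call a gapped system **dimerized** if it has two $O(n)$-invariant states that are exchanged by translation and have trivial $SO(n)$ index. This is the description of the south pole point in [Ra], whose central result separates it from the AKLT chain for $G=SO(n)$. We can now treat every subgroup.

**Corollary 9.2.** Let $n\geq4$ be even and let $G\subset O(n)$ be closed. A dimerized system and the $SO(n)$ AKLT system are in the same $G$-phase if and only if $G\subset SO(n)$ and one of $s_\pm$ restricts to zero on the image of $G$ in $PSO(n)$.

*Proof.* An equivariant bijection between the two pairs of states exists exactly when $G\subset SO(n)$. All four states have maximally mixed one-site marginals. So, for any such $G$, they are unsaturated and have equal charges.

Translation changes the refined index by $v$, so the dimerized states have indices $0$ and $v$. By Theorems 3.2 and 8.1, the systems are in the same phase exactly when the unordered pairs $\{0,v\}$ and $\{s_+,s_-\}$ agree after restriction. Since $s_-=s_++v$ and $2v=0$, this is the stated condition. ∎

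For example, the two systems are in the same phase for $G=U(n/2)$. On this subgroup one half-spin representation is projectively $\bigwedge^{\rm even}\mathbb C^{n/2}$, which is a linear representation of $U(n/2)/\{\pm1\}$.
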